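\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\dom}{\mathcal D}
\newcommand{\rd}{\mathrm d}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\cn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
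\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Passive scalars on spheres]{Spectral gaps and decay of passive scalars on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B40; 35K10, 35B10, 47A55, 58J50, 76F25}
\keywords{Advection--diffusion equation, superexponential decay, spectral gap, exponential dichotomy, Floquet solution, Zoll manifold.}

\begin{abstract}
We show that a diffusing scalar carried by a time-dependent flow on a sphere, or on any Zoll manifold, cannot decay faster than exponentially, and that its length scale stays bounded away from zero. The velocity may be arbitrarily large and need only be measurable in time. In space it suffices that it is bounded and equicontinuous or, on the round two-sphere, bounded in $H^1$. On tori, an exponential lower bound was conjectured by Miles and Doering and disproved by Rowan. For time-periodic coefficients we also solve the completeness problem for Floquet solutions on these manifolds: every solution is the sum of its Floquet series. Both results follow from an abstract theorem on the stability of infinitely many spectral gaps under non-autonomous perturbations that violate the usual gap condition.
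\end{abstract}

\maketitle

\section{Introduction}

Lower bounds for solutions of the advection--diffusion equation
\begin{equation}\label{eq:AD}
 \partial_t\theta+u(t,x)\cdot\nabla\theta=\kappa\Delta\theta
\end{equation}
on a closed manifold limit the extent to which stirring can speed up dissipation. For a general bounded velocity field $u$, the known lower bound for $\|\theta(t)\|_{L^2}$ is doubly exponential, see \cite{Poon}, \cite{MD}, \cite{KX}. Working on tori, Miles and Doering \cite{MD} conjectured that diffusion halts the formation of small scales, so that the decay is at most exponential. Rowan \cite{Rowan} disproved this by means of incompressible flows that are bounded on $\T^2$, uniformly Lipschitz on $\T^3$, and uniformly smooth on $\T^4$. For time-dependent flows, exponential lower bounds have been obtained in special cases, e.g.\ for shear flows, for rapidly oscillating periodic flows, and for certain random flows, see \cite{AX}, \cite{HPRY}, \cite{Stacy}. A related problem, which arose in the stability theory of periodic fluid motion, is whether the Floquet solutions of a time-periodic parabolic equation are complete. It is well understood for scalar equations on an interval \cite{CLM} and under gap conditions \cite[Chapter~5]{Ku93}, while the lack of general results is stressed in \cite[Section~9]{Ku16}.

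We answer both questions affirmatively on the spheres $\Sp^d$, $d\ge2$, and on all Zoll manifolds. If the vector fields $u(t)$ are bounded and equicontinuous, then there is a constant $\Gamma$ such that every non-zero solution of \eqref{eq:AD} satisfies
\begin{equation}\label{eq:intro}
 \|\theta(t)\|_{H^1}\le \Gamma N_0\|\theta(t)\|_{L^2},\qquad
 \|\theta(t)\|_{L^2}\ge \Gamma^{-1}\e^{-\kappa\Gamma^2N_0^2t}\,\|\theta(0)\|_{L^2}
\end{equation}
for all $t\ge0$, where $N_0=\|\theta(0)\|_{H^1}/\|\theta(0)\|_{L^2}$. On round spheres we can also allow unbounded velocities, in particular all flows of bounded enstrophy on $\Sp^2$. We assume no smallness, no regularity in time, and no incompressibility. To our knowledge, these are the first closed manifolds of dimension $\ge2$ on which superexponential decay is excluded for all uniformly smooth flows; for examples of mixing flows on $\Sp^2$ see \cite{DZN}. Our bound for $\Gamma$ is exponential in the P\'eclet number. We do not prove the stronger prediction of a decay rate that stays bounded as $\kappa\to0$.

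In Section~\ref{sec:gaps} we consider a self-adjoint operator $\Lambda$ whose spectrum lies in an arithmetic progression. The spectral gaps of $\Lambda^2$ are of the same order as the perturbations $B(t)\Lambda$, so that Neumann series arguments as in \cite{CT} require $B$ to be small. We show that all high gaps survive, whatever the size of $B$, if the operators $B(t)$ are skew-adjoint and commute to leading order, also after conjugation by $\e^{\I\varphi\Lambda}$.

The proof uses averaging along the group $\e^{\I\varphi\Lambda}$. This method is due to Weinstein \cite{We}; see \cite{Sj} for non-unitary conjugations and \cite{BGMR} for time-dependent Schr\"odinger equations. The closest earlier work is \cite{IM}, where a conjugation of this kind removes the off-diagonal part of the transport term in the construction of inertial manifolds for the Navier--Stokes equations on $\Sp^2$. However, a conjugation built from the velocity at a single time produces a term containing $\partial_tu$, over which we have no control. We therefore average over $\varphi$ and $t$ simultaneously, against the Green's function of the Cauchy--Riemann operator on a cylinder. The result is an operator version of the similarity principle for generalized analytic functions \cite{Ve}.

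In Section~\ref{sec:dich} we construct an exponential dichotomy in each high gap, with constants that do not depend on the gap, and deduce the abstract form of \eqref{eq:intro}. Section~\ref{sec:per} treats periodic perturbations: we prove that Floquet series converge and we locate the Floquet exponents. The applications to \eqref{eq:AD} are given in Section~\ref{sec:appl}.

We write $\dom(B)$, $\Ker B$, $\Ran B$, and $\sigma(B)$ for the domain, kernel, range, and spectrum of an operator $B$. All families of operators are strongly measurable, and their integrals are taken in the strong sense. A family $B(t)$, $t\in\R$, is identified with the multiplication operator that it induces on vector-valued functions.

\section{Stability of spectral gaps}\label{sec:gaps}

Let $\Lambda$ be a self-adjoint operator with compact resolvent in a separable Hilbert space $\cH$ such that
\[
 \sigma(\Lambda)\subset\nu+\N_0\quad\text{for some }\nu\ge\tfrac12 .
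\]
The indices $\ell$, $m$ always range over $\nu+\N_0$, and $\Pi_\ell$ is the orthogonal projection onto $\Ker(\Lambda-\ell)$. We set $\cV:=\dom(\Lambda)$ and, for bounded operators $B$ in $\cH$,
\[
 B^\varphi:=\e^{\I\varphi\Lambda}B\,\e^{-\I\varphi\Lambda},\quad\varphi\in\R.
\]
Note that $\Pi_\ell B^\varphi\Pi_m=\e^{\I\varphi(\ell-m)}\Pi_\ell B\Pi_m$, so that $B^\varphi$ is $2\pi$-periodic in $\varphi$.

The size of a bounded operator $B:\cV\to\cH$ will be measured by
\[
 \cn{B}:=\sup_\ell\|B\Pi_\ell\|.
\]
For $\mu\in\R$ and $h\ge1$ we have $\sum_\ell(h^2+(\ell-\mu)^2)^{-1}\le h^{-2}+\pi h^{-1}\le5/h$. Hence the Cauchy--Schwarz inequality yields the relative bounds
\begin{equation}\label{eq:rel}
 \|Bx\|^2\le\cn{B}^2\Big(\sum_\ell\|\Pi_\ell x\|\Big)^2
 \le5\,\cn{B}^2\big(h\|x\|^2+h^{-1}\|(\Lambda-\mu)x\|^2\big),\quad x\in\cV.
\end{equation}
As in \cite{CT}, we use such bounds in quadratic form and adapt them to the gap under consideration.

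\begin{definition}\label{def:type}
Let $\beta,\gamma\ge1$ and $0<\eps\le1$. A family $S(t)$, $t\in\R$, of bounded operators in $\cH$ is called \emph{$\gamma$-regular} if, for all $t,t',\varphi\in\R$,
\begin{equation}\label{eq:reg}
 \|S(t)\|\le\gamma,\quad \|(S(t)+S(t)^*)\Lambda\|\le\gamma,\quad
 \big\|[S(t)^\varphi,S(t')]\Lambda\big\|\le\gamma .
\end{equation}
A family $A(t):\dom(\Lambda^2)\to\cH$, $t\in\R$, is \emph{of type $(\beta,\gamma,\eps)$} if
\[
 A(t)=(S(t)+R(t))\Lambda+Q(t),
\]
where $S$ is $\gamma$-regular and $\cn{S(t)}\le\beta$, $\cn{R(t)}\le\eps$, $\|Q(t)\|\le\beta$ for all $t$. It is \emph{admissible} if there is a $\beta$ such that, for every $\eps\in(0,1]$, it is of type $(\beta,\gamma,\eps)$ for some $\gamma$.
\end{definition}

For an interval $I\subset\R$ let $\cW(I):=H^1(I;\cH)\cap L^2(I;\dom(\Lambda^2))$. Functions in $\cW(I)$ are continuous on $\overline I$ with values in $\cV$, and they tend to $0$ in $\cV$ at infinite end-points of $I$. We set $\cX:=L^2(\R;\cH)$ and consider the operators
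\[
 L^0_\mu:=\partial_t+\Lambda^2-\mu^2,\qquad L_\mu:=L_\mu^0+A
\]
from $\cW(\R)$ to $\cX$. If $\mu>0$ and $\dist(\mu,\nu+\Z)\ge\eta>0$, then $|\ell^2-\mu^2|\ge\eta\mu$ for all $\ell$. In this case the Fourier transform in $t$ shows that $L^0_\mu$ is bijective and that $\|(L^0_\mu)^{-1}\|\le(\eta\mu)^{-1}$ in $\cX$.

The main point of the following theorem is that the constant $K$ does not depend on $\gamma$.

\begin{theorem}\label{thm:gap}
For every $\eta\in(0,\frac12]$ there exists $c=c(\eta)>0$ such that the following holds for $\beta,\gamma\ge1$ and $K:=\e^{c\beta}$. If
\begin{equation}\label{eq:H}
 A\text{ is of type }(\beta,\gamma,1/K),\qquad \mu\ge K\gamma^2,\qquad \dist(\mu,\nu+\Z)\ge\eta,
\end{equation}
then $L_\mu:\cW(\R)\to\cX$ is bijective and
\begin{equation}\label{eq:main}
 \eta\mu\|v\|_\cX\le\|L^0_\mu v\|_\cX\le K\|L_\mu v\|_\cX,\quad v\in\cW(\R).
\end{equation}
\end{theorem}

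Clearly, the theorem remains true if $c$ is increased.

\begin{proof}
The constant $c$ will be chosen at the end. We use the time variable $\tau=2\mu t$; this affects neither Definition~\ref{def:type} nor the norms of operators in $\cX$. Let
\[
 J:=\Lambda-\mu,\qquad D:=\partial_\tau+J,\qquad b:=\tfrac12S,
\]
where $\dom(D):=H^1(\R;\cH)\cap L^2(\R;\cV)$. Then $D$ is boundedly invertible in $\cX$. Since $\mu\le\ell+|\ell-\mu|$ implies $\mu/(\ell|\ell-\mu|)\le\eta^{-1}+2\le2/\eta$, we have
\begin{equation}\label{eq:D}
 \eta\|v\|\le\|Jv\|\le\|Dv\|,\qquad\|\Lambda^{-1}v\|\le\frac2{\eta\mu}\|Dv\|,\qquad v\in\dom(D).
\end{equation}

\emph{Step 1: Reduction to $D+b$.} With $Y:=2\Lambda(L_\mu^0)^{-1}$ we can write
\[
 L_\mu(L^0_\mu)^{-1}=(D+b)D^{-1}+b(Y-D^{-1})+\tfrac12RY+Q(L_\mu^0)^{-1}.
\]
Let $\omega$ be the Fourier variable dual to $\tau$ and let $k=\ell-\mu$. On $L^2(\R;\Ran\Pi_\ell)$, the operators $Y$ and $Y-D^{-1}$ are the Fourier multipliers
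\[
 \frac{\ell/\mu}{\I\omega+k\frac{\ell+\mu}{2\mu}}\qquad\text{and}\qquad
 \frac k\mu\cdot\frac{\I\omega+k/2}{(\I\omega+k)\big(\I\omega+k\frac{\ell+\mu}{2\mu}\big)},
\]
respectively. Hence $\|JY\|\le2$ and $\|Y-D^{-1}\|\le2/\mu$. By \eqref{eq:rel} with $h=1$, we have $\|R(t)x\|\le3(\eta K)^{-1}\|Jx\|$. Using \eqref{eq:H}, we conclude that
\begin{equation}\label{eq:red}
 \big\|L_\mu(L^0_\mu)^{-1}-(D+b)D^{-1}\big\|
 \le\frac\gamma\mu+\frac3{\eta K}+\frac\beta{\eta\mu}\le\frac{5\beta}{\eta K}.
\end{equation}

\emph{Step 2: Averaging.} For $k\in\Z\setminus\{0\}$ let $g_k(\tau):=\sgn(k)\,\e^{-k\tau}$ if $k\tau>0$ and $g_k(\tau):=0$ otherwise, so that $g_k'+kg_k=\delta_0$. Let $g_0:=0$. The function $G(\tau,\varphi):=\sum_kg_k(\tau)\e^{-\I k\varphi}$ satisfies
\begin{equation}\label{eq:G}
 \int_\R\Big(\frac1{2\pi}\int_0^{2\pi}|G(\tau,\varphi)|^2\,\rd\varphi\Big)^{1/2}\rd\tau
 =\int_\R\frac{\rd\tau}{\sqrt{\e^{2|\tau|}-1}}=\pi .
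\end{equation}
We define
\[
 \overline b(\tau):=\frac1{2\pi}\int_0^{2\pi}b(\tau)^\varphi\,\rd\varphi,\qquad
 \Phi(\tau):=-\frac1{2\pi}\int_\R\int_0^{2\pi}G(\tau',\varphi)\,b(\tau-\tau')^\varphi\,\rd\varphi\,\rd\tau'.
\]
Parseval's identity gives
\[
 \frac1{2\pi}\int_0^{2\pi}\|b(\tau)^\varphi x\|^2\,\rd\varphi=\sum_\ell\|b(\tau)\Pi_\ell x\|^2\le\beta^2\|x\|^2,\quad x\in\cH.
\]
Together with \eqref{eq:G} and the Cauchy--Schwarz inequality, this shows that
\begin{equation}\label{eq:Phi}
 \|\Phi(\tau)\|\le\pi\beta,\quad\tau\in\R.
\end{equation}

In terms of the blocks $b_{\ell m}:=\Pi_\ell b\,\Pi_m$ and $\Phi_{\ell m}:=\Pi_\ell\Phi\,\Pi_m$, we have $\overline b=\sum_\ell b_{\ell\ell}$ and $\Phi_{\ell m}=-g_{\ell-m}*b_{\ell m}$. Thus $\Phi_{\ell m}$ is a bounded Lipschitz function and
\[
 (\partial_\tau+\ell-m)\Phi_{\ell m}=\Pi_\ell(\overline b-b)\Pi_m .
\]
For $v\in H^1(\R;\Ran\Pi_m)$ it follows that $D\Pi_\ell\Phi v=\Pi_\ell(\Phi Dv+(\overline b-b)v)$ for all $\ell$. Now $D$ is the orthogonal sum of its parts in the spaces $L^2(\R;\Ran\Pi_\ell)$, and finite sums of such functions $v$ form a core for $D$. Therefore $\Phi\,\dom(D)\subset\dom(D)$ and
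\begin{equation}\label{eq:hom}
 D\Phi-\Phi D=\overline b-b\quad\text{on }\dom(D).
\end{equation}
In particular, $\Phi$ is bounded on $\dom(D)$ with the graph norm, and so the operators $\e^{r\Phi}$, $r\in\R$, are isomorphisms of $\dom(D)$. By \eqref{eq:hom},
\[
 D\e^{r\Phi}=\e^{r\Phi}D+\int_0^r\e^{\rho\Phi}(\overline b-b)\e^{(r-\rho)\Phi}\,\rd\rho,
\]
and hence, by \eqref{eq:Phi},
\begin{equation}\label{eq:graph}
 \|D\e^{r\Phi}v\|\le\e^{\pi\beta}\big(\|Dv\|+2\gamma\|v\|\big),\quad r\in[0,1].
\end{equation}

\emph{Step 3: Conjugation.} The operator $a:=\frac12(\overline b-\overline b{}^*)$ is skew-adjoint, commutes with every $\Pi_\ell$, and has norm $\le\gamma$. On $L^2(\R;\Ran\Pi_\ell)$, the operator $D+a$ is the sum of the skew-adjoint operator $\partial_\tau+a$ and the real number $\ell-\mu$. Thus $D+a$ is boundedly invertible and
\begin{equation}\label{eq:Da}
 \|(D+a)^{-1}\|\le1/\eta .
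\end{equation}
Let $b_\rho:=(1-\rho)b+\rho\overline b$. By \eqref{eq:hom}, we have on $\dom(D)$
\[
 \frac{\rd}{\rd\rho}\,\e^{\rho\Phi}(D+b_\rho)\e^{(1-\rho)\Phi}=\e^{\rho\Phi}[\Phi,b_\rho]\e^{(1-\rho)\Phi}.
\]
Integrating over $\rho\in[0,1]$, we obtain
\[
 Z:=(D+b)\e^\Phi-\e^\Phi(D+a)=\int_0^1\e^{\rho\Phi}[b_\rho,\Phi]\e^{(1-\rho)\Phi}\,\rd\rho+\e^\Phi(\overline b-a).
\]
Since $\e^{\I\varphi\Lambda}$ commutes with $\Lambda$, condition \eqref{eq:reg} implies $\|[b(\tau)^\varphi,b(\tau')^{\varphi'}]\Lambda\|\le\gamma$ for all $\tau,\tau',\varphi,\varphi'$. Hence $\|[b_\rho,\Phi]\Lambda\|\le\pi\gamma$ by \eqref{eq:G}. Condition \eqref{eq:reg} also yields $\|(\overline b-a)\Lambda\|\le\gamma/2$. Using \eqref{eq:Phi}, \eqref{eq:D}, \eqref{eq:graph}, and \eqref{eq:Da}, we find that
\begin{align*}
 \|Zv\|&\le4\gamma\,\e^{\pi\beta}\max_{0\le r\le1}\|\Lambda^{-1}\e^{r\Phi}v\|\\
 &\le\frac{8\gamma\,\e^{2\pi\beta}}{\eta\mu}\big(\|(D+a)v\|+3\gamma\|v\|\big)
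 \le\frac{32\gamma^2\e^{2\pi\beta}}{\eta^2\mu}\|(D+a)v\|.
\end{align*}
If $K\ge64\,\eta^{-2}\e^{3\pi\beta}$, then $\|\e^{-\Phi}Z(D+a)^{-1}\|\le\frac12$ by \eqref{eq:H}. In this case the factorization
\[
 (D+b)\e^\Phi=\e^\Phi\big(I+\e^{-\Phi}Z(D+a)^{-1}\big)(D+a)
\]
shows that $D+b$ is boundedly invertible with $\|(D+b)^{-1}\|\le2\eta^{-1}\e^{2\pi\beta}$.

\emph{Step 4: Conclusion.} By \eqref{eq:rel} with $h=20\beta^2$, we have $\|bv\|\le10\beta^2\|v\|+\frac12\|Dv\|$. Therefore $\|Dv\|\le2\|(D+b)v\|+20\beta^2\|v\|$, and so
\[
 \|D(D+b)^{-1}\|\le K_1:=2+40\beta^2\eta^{-1}\e^{2\pi\beta}.
\]
Choose $c$ such that $\e^{c\beta}\ge\max\{64\,\eta^{-2}\e^{3\pi\beta},\,10\beta\eta^{-1}K_1\}$ for all $\beta\ge1$. Then the right hand side of \eqref{eq:red} is at most $1/(2K_1)$. By a Neumann series, $L_\mu(L_\mu^0)^{-1}$ is invertible in $\cX$ and its inverse has norm $\le2K_1\le K$.
\end{proof}

\begin{remark}\label{rem:CT}
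Suppose that $A=B\Lambda$ is constant and that all we know is $\|B\|\le\delta$. Then $\|Ax\|^2\le\frac12\delta^2(\ell^2\|x\|^2+\ell^{-2}\|\Lambda^2x\|^2)$, and the condition in \cite[Theorem~2.1~ii)]{CT} for the stability of the gap $(\ell^2,(\ell+1)^2)$ takes the form $2\delta\ell+O(1)<2\ell+1$. For large $\ell$ it holds if $\delta<1$ and fails if $\delta>1$.

Without further structure this threshold is genuine. If $X$ generates the rotations of $\Sp^2$ about an axis, then $-\Delta+\I\delta X$ has the eigenvalues $n(n+1)+\delta j$, $|j|\le n$. For $\delta\ge1$ consecutive eigenvalues are at most $\delta$ apart, so that \eqref{eq:main} fails for all large $\mu$. The operator $S=\I\delta X\Lambda^{-1}$, where $\Lambda=(\frac14-\Delta)^{1/2}$, violates only the second condition in \eqref{eq:reg}.
\end{remark}

\section{Exponential dichotomies and lower bounds}\label{sec:dich}

In this section we apply Theorem~\ref{thm:gap} to the evolution equation
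\begin{equation}\label{eq:ev}
 \theta'+\Lambda^2\theta+A(t)\theta=0,
\end{equation}
where $A$ is of type $(\beta,\gamma,\eps)$. Solutions are understood to belong to $\cW(I)$ on bounded intervals $I$. Since $\ell\ge\frac12$, we have
\begin{equation}\label{eq:A}
 \|A(t)x\|\le4\beta\sum_\ell\ell\,\|\Pi_\ell x\|,\quad x\in\dom(\Lambda^2).
\end{equation}
By \eqref{eq:rel}, $A(t)$ has $\Lambda^2$-bound $0$, uniformly in $t$. Hence maximal $L^2$-regularity for $\Lambda^2$ and a Neumann series on short intervals show that, for $s\in\R$ and $x\in\cV$, there is a unique solution $\theta(t)=U(t,s)x$, $t\ge s$, with $\theta(s)=x$. The operators $U(t,s)$ are bounded in $\cV$, locally uniformly in $t$. Note that $\theta$ solves \eqref{eq:ev} if and only if $v(t)=\e^{\mu^2t}\theta(t)$ solves $L_\mu v=0$.

It is classical that invertibility of $L_\mu$ leads to an exponential dichotomy, see e.g.\ \cite{CL}. We give a direct proof because we need constants that are uniform in $\mu$. Let
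\[
 E_\mu:=\sum_{\ell<\mu}\Pi_\ell,\qquad\|x\|_\mu:=\|(\Lambda+\mu)x\|,\quad x\in\cV .
\]

\begin{theorem}\label{thm:dich}
For every $\eta\in(0,\frac12]$ there exists $c=c(\eta)>0$ such that, if \eqref{eq:H} holds with $K:=\e^{c\beta}$, there are projections $P_\mu(s)$, $s\in\R$, in $\cV$ with the following properties.
\begin{enumerate}
\item[{\rm i)}] We have $\rank P_\mu(s)=\rank E_\mu$ and $U(t,s)P_\mu(s)=P_\mu(t)U(t,s)$ for $t\ge s$.
\item[{\rm ii)}] For $t\ge s$,
\begin{alignat*}{2}
 \|U(t,s)x\|_\mu&\le K\,\e^{-\mu^2(t-s)}\|x\|_\mu,&\quad&x\in\Ker P_\mu(s),\\
 \|U(t,s)x\|_\mu&\ge K^{-1}\e^{-\mu^2(t-s)}\|x\|_\mu,&&x\in\Ran P_\mu(s).
\end{alignat*}
\item[{\rm iii)}] The projections $P_\mu(s)$ and $I-P_\mu(s)$ have norm $\le K$ with respect to $\|\cdot\|_\mu$, and
\[
 \|(P_\mu(s)-E_\mu)x\|_\mu\le K\|\Lambda x\|,\quad x\in\cV.
\]
\item[{\rm iv)}] If $\mu\to\infty$ subject to \eqref{eq:H}, with $A$, $\beta$, $\gamma$ fixed, then $P_\mu(s)\to I$ strongly in $\cV$.
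\end{enumerate}
\end{theorem}

\begin{proof}
Let $K_0$ be the constant in Theorem~\ref{thm:gap}, and choose $c$ such that $K\ge1+8\beta\eta^{-1}K_0$ for all $\beta\ge1$. For $s\in\R$ and $x\in\cV$ we set
\[
 v_0(t):=\begin{cases}\phantom{-}\e^{-(t-s)(\Lambda^2-\mu^2)}(I-E_\mu)x,&t>s,\\ -\e^{-(t-s)(\Lambda^2-\mu^2)}E_\mu x,&t<s.\end{cases}
\]
Then $v_0$ belongs to $\cW(s,\infty)$ and $\cW(-\infty,s)$, it solves $L^0_\mu v_0=0$ on both half-lines, it has the jump $x$ at $s$, and $\|v_0(t)\|_\mu\le\|x\|_\mu$. By \eqref{eq:A}, for $\pm(t-s)>0$,
\[
 \|A(t)v_0(t)\|\le4\beta\sum_{\pm(\ell-\mu)>0}\e^{-\mu|\ell-\mu||t-s|}\,\ell\,\|\Pi_\ell x\|.
\]
If the indices $\ell$ on either side of $\mu$ are numbered by $j=0,1,\dots$ according to their distance from $\mu$, then $|\ell-\mu|\ge\eta+j\ge\eta(2j+1)$. We square, integrate over $t$, and use Hilbert's inequality $\sum_{j,k\ge0}y_jy_k/(j+k+1)\le\pi\sum_jy_j^2$ to obtain
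\begin{equation}\label{eq:Av0}
 \|Av_0\|_\cX^2\le\frac{8\pi\beta^2}{\eta\mu}\|\Lambda x\|^2 .
\end{equation}
Let $w:=-L_\mu^{-1}Av_0\in\cW(\R)$. The function $\Pi_\ell w$ is the convolution of $\Pi_\ell L_\mu^0w$ with a kernel of $L^2$-norm $(2|\ell^2-\mu^2|)^{-1/2}$, and $(\ell+\mu)/(2|\ell-\mu|)\le2\mu/\eta$. Hence, by \eqref{eq:main} and \eqref{eq:Av0},
\begin{equation}\label{eq:w}
 \sup_{t\in\R}\|w(t)\|_\mu\le\Big(\frac{2\mu}\eta\Big)^{1/2}K_0\|Av_0\|_\cX\le\frac{8\beta K_0}\eta\|\Lambda x\|.
\end{equation}
Thus $v:=v_0+w$ solves $L_\mu v=0$ on both half-lines, has the jump $x$ at $s$, and satisfies
\begin{equation}\label{eq:v}
 \|v(t)\|_\mu\le K\|x\|_\mu,\quad t\ne s.
\end{equation}
It is the only solution with this jump in $\cW(-\infty,s)\times\cW(s,\infty)$, because the difference of two such solutions lies in $\cW(\R)$ and $L_\mu$ is injective.

Denote by $\cV_+(s)$ and $\cV_-(s)$ the sets of values at $s$ of the solutions of $L_\mu v=0$ in $\cW(s,\infty)$ and in $\cW(-\infty,s)$, respectively. The existence and uniqueness of $v$ show that $\cV$ is the direct sum of $\cV_-(s)$ and $\cV_+(s)$. The projection onto $\cV_-(s)$ along $\cV_+(s)$ is given by
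\begin{equation}\label{eq:P}
 P_\mu(s)x:=-v(s-)=E_\mu x-w(s).
\end{equation}

i) Restricting and extending solutions, we see that $U(t,s)\cV_\pm(s)\subset\cV_\pm(t)$; this is the intertwining relation. Condition \eqref{eq:H} is preserved if $A$ is replaced by $rA$, $r\in[0,1]$. By \eqref{eq:P}, the corresponding projections depend on $r$ continuously in the operator norm of $\cV$. For $r=0$ we obtain $E_\mu$, and so the ranks agree.

ii) If $x\in\cV_+(s)$, then $v(t)=\e^{\mu^2(t-s)}U(t,s)x$ for $t>s$ by uniqueness, and the first estimate follows from \eqref{eq:v}. If $x\in\cV_-(s)$ and $t>s$, then the solution with the jump $-\e^{\mu^2(t-s)}U(t,s)x\in\cV_-(t)$ at time $t$ takes the value $x$ at time $s$. So the second estimate also follows from \eqref{eq:v}.

iii) This is immediate from \eqref{eq:w}, \eqref{eq:v}, and \eqref{eq:P}.

iv) By iii), the projections $P_\mu(s)$ are uniformly bounded in $\cV$. Hence it suffices to consider finite sums $x$ of eigenvectors of $\Lambda$. For such $x$ and large $\mu$, we have $E_\mu x=x$ and $\|Av_0\|_\cX=O(\mu^{-1})$. Then $\|w(s)\|_\mu=O(\mu^{-1/2})$ by the first inequality in \eqref{eq:w}.
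\end{proof}

The next theorem is the abstract version of \eqref{eq:intro}.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds with $K:=\e^{c\beta}$. Let $A$ be of type $(\beta,\gamma,1/K)$, let $\theta$ be a solution of \eqref{eq:ev} on $[0,\infty)$ with $\theta_0:=\theta(0)\ne0$, and set $N:=\gamma^2+\|\Lambda\theta_0\|/\|\theta_0\|$. Then, for all $t\ge0$,
\[
 \|\Lambda\theta(t)\|\le KN\|\theta(t)\|,\qquad\|\theta(t)\|\ge K^{-1}\e^{-K^2N^2t}\|\theta_0\|.
\]
\end{theorem}

\begin{proof}
Let $K_0$ be the constant in Theorem~\ref{thm:dich} for $\eta=\frac12$. We may assume that $K_0\ge(32\beta)^2$, and we choose $c$ such that $K\ge200K_0^6$. Fix $\mu\in\nu+\frac12+\Z$ with $4K_0N\le\mu\le5K_0N$, and set
\[
 \theta_-(t):=P_\mu(t)\theta(t),\qquad\theta_+(t):=\theta(t)-\theta_-(t).
\]
By Theorem~\ref{thm:dich}~iii), we have $\|\theta_+(0)\|\le(1+K_0)\mu^{-1}\|\Lambda\theta_0\|\le\frac12\|\theta_0\|$. Since $\|\theta_0\|_\mu\le2\mu\|\theta_0\|$, it follows that
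\[
 \|\theta_-(0)\|_\mu\ge\tfrac12\mu\|\theta_0\|,\qquad\|\theta_+(0)\|_\mu\le5\|\theta_-(0)\|_\mu .
\]
Now Theorem~\ref{thm:dich}~ii) yields $\|\theta_+(t)\|_\mu\le5K_0^2\|\theta_-(t)\|_\mu$ for all $t\ge0$. Using parts ii) and iii) once more, we obtain
\begin{gather}
 \|\theta(t)\|_\mu\ge K_0^{-1}\|\theta_-(t)\|_\mu\ge\tfrac12\mu K_0^{-2}\e^{-\mu^2t}\|\theta_0\|,\label{eq:low}\\
 \|\theta(t)\|_\mu\le6K_0^2\|\theta_-(t)\|_\mu\le6\e K_0^4\|\theta(t')\|_\mu,\quad t'\in I_t:=[t,t+\mu^{-2}].\label{eq:back}
\end{gather}

Next we use the smoothing effect of the equation. For $0<r\le1$ we have $\sum_\ell\ell^2\e^{-2r\ell^2}\le r^{-3/2}$. Hence, by \eqref{eq:A}, $\|A(t')\e^{-r\Lambda^2}\|\le4\beta r^{-3/4}$. Duhamel's formula shows that the finite quantity $F:=\int_{I_t}\|A(t')\theta(t')\|\,\rd t'$ satisfies
\[
 F\le16\beta\mu^{-1/2}\big(\|\theta(t)\|+F\big)\le\tfrac12\big(\|\theta(t)\|+F\big),
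\]
and thus $F\le\|\theta(t)\|$. Since $\|(\Lambda+\mu)\e^{-r\Lambda^2}\|\le r^{-1/2}+\mu$, a second application of Duhamel's formula gives
\[
 \mu^2\int_{I_t}\|\theta(t')\|_\mu\,\rd t'\le3\mu\big(\|\theta(t)\|+F\big)\le6\mu\|\theta(t)\|.
\]
Averaging \eqref{eq:back} over $t'\in I_t$, we arrive at $\|\theta(t)\|_\mu\le36\,\e K_0^4\mu\|\theta(t)\|$. This proves the first claim and, together with \eqref{eq:low}, the second.
\end{proof}

\section{Periodic perturbations}\label{sec:per}

Suppose now that $A(t+T)=A(t)$ for some $T>0$. A \emph{Floquet solution} of \eqref{eq:ev} is a solution of the form $\e^{-\lambda t}\sum_{j=0}^Jt^jp_j(t)$ with $T$-periodic functions $p_j$. The Floquet solutions are precisely the solutions whose initial value is a root vector of the monodromy operator $U(T,0)$ for a non-zero eigenvalue $z=\e^{-\lambda T}$. We call $-T^{-1}\log|z|$ a \emph{decay rate}, and we count it according to the algebraic multiplicities of all eigenvalues of modulus $|z|$.

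\begin{theorem}\label{thm:floquet}
Let $A$ be admissible and $T$-periodic. Then $U(T,0)$ is compact and injective in $\cV$, and the following hold.
\begin{enumerate}
\item[{\rm i)}] For every $\eta\in(0,\frac12)$ and all sufficiently large $\ell$, exactly $\rank\Pi_\ell$ decay rates lie in $((\ell-\eta)^2,(\ell+\eta)^2)$, and none lies in $[(\ell+\eta)^2,(\ell+1-\eta)^2]$.
\item[{\rm ii)}] For large $\mu\in\nu+\frac12+\Z$, the operator $P_\mu(0)$ is the Riesz projection of $U(T,0)$ associated with the decay rates $<\mu^2$. Every solution $\theta$ on $[0,\infty)$ is the limit in $\cV$, uniformly for $t\ge0$, of the finite sums of Floquet solutions $U(t,0)P_\mu(0)\theta(0)$ as $\mu\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Injectivity follows from Theorem~\ref{thm:lower}. Fix $\eta\in(0,\frac12]$. Since $A$ is admissible, Theorem~\ref{thm:dich} applies to all large $\mu$ with $\dist(\mu,\nu+\Z)\ge\eta$. The subspaces $\cV_\pm(s)$ in its proof are $T$-periodic in $s$, so that $P_\mu(0)$ commutes with $U(T,0)$. Further,
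\begin{equation}\label{eq:rem}
 \|U(t,0)(I-P_\mu(0))x\|_\mu\le K^2\e^{-\mu^2t}\|x\|_\mu,\quad t\ge0,\ x\in\cV.
\end{equation}
Letting $\mu\to\infty$, we see that $U(T,0)$ is a norm limit of operators of finite rank, and hence compact.

By Theorem~\ref{thm:dich}~ii), the spectra of the parts of $U(T,0)$ in $\cV_+(0)$ and $\cV_-(0)$ lie in $\{|z|\le\e^{-\mu^2T}\}$ and $\{|z|\ge\e^{-\mu^2T}\}$, respectively. Neither part has an eigenvalue on the circle $|z|=\e^{-\mu^2T}$. Indeed, an eigenvector in $\cV_\pm(0)$ would give rise to a solution $v$ of $L_\mu v=0$ with $\|v(\pm nT)\|=\|v(0)\|\ne0$ for all $n\in\N$, whereas $v(t)\to0$ as $t\to\pm\infty$.

Thus $\mu^2$ is not a decay rate, $P_\mu(0)$ is the Riesz projection associated with the decay rates $<\mu^2$, and their number is $\rank E_\mu$. This proves i) and the first claim in ii). The convergence in ii) follows from Theorem~\ref{thm:dich}~iv) for $0\le t\le1$ and from \eqref{eq:rem} for $t\ge1$.
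\end{proof}

\section{Applications}\label{sec:appl}

Let $M$ be a Zoll manifold, i.e.\ a closed connected Riemannian manifold of dimension $d\ge2$ all of whose geodesics are closed with primitive length $2\pi$. By \cite{We}, \cite{CdV}, there is a self-adjoint classical pseudodifferential operator $\Lambda$ in $\cH=L^2(M)$ such that $\Lambda-\sqrt{-\Delta}$ has order $-1$ and $\sigma(\Lambda)\subset\nu+\N_0$ for some $\nu\in\R$. After a smoothing modification of finite rank we may assume that $\nu\ge\frac12$. Then $\Delta+\Lambda^2$ is bounded, and $\|\Lambda f\|$ is equivalent to $\|f\|_{H^1}$. On the round sphere $\Sp^d$ we simply take
\[
 \Lambda=\sqrt{-\Delta+\nu^2},\qquad\nu=\tfrac{d-1}2,
\]
so that $\Ran\Pi_{\nu+n}$ is the space of spherical harmonics of degree $n$.

For $\kappa>0$ we consider the equation
\begin{equation}\label{eq:ADq}
 \partial_t\theta+u(t,x)\cdot\nabla\theta+q(t,x)\theta=\kappa\Delta\theta,\qquad\theta(0)=\theta_0\in H^1(M),
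\end{equation}
where $q$ is a bounded measurable complex-valued function and $u$ is a measurable real vector field. We assume that $\sup_{t\ge0}\|u(t)\|_{\mathcal Y}<\infty$ in one of the following three settings:
\begin{enumerate}
\item[(a)] $\mathcal Y=C^0(M)$, and the fields $u(t)$, $t\ge0$, are equicontinuous;
\item[(b)] $\mathcal Y=C^\alpha(M)$ for some $\alpha\in(0,1)$;
\item[(c)] $M=\Sp^d$ and $\mathcal Y=H^s(\Sp^d)$ for some $s>\frac{d-1}2$.
\end{enumerate}
In each case we set
\[
 \Pe:=1+\kappa^{-1}\Big(\sup_{t\ge0}\|u(t)\|_{\mathcal Y}+\|q\|_{L^\infty}\Big).
\]
Below, $C$ denotes constants that depend only on $M$ and on $\alpha$ or $s$.

\subsection{Passive scalars}

For a vector field $w$ on $M$ let $B_w:=(w\cdot\nabla)\Lambda^{-1}$. Clearly,
\begin{equation}\label{eq:Binf}
 \cn{B_w}\le\|B_w\|\le C\|w\|_{L^\infty}.
\end{equation}
The fields in case (c) may be unbounded, and for them we need the following estimate.

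\begin{lemma}\label{lem:cluster}
If $M=\Sp^d$ and $s>\frac{d-1}2$, then $B_w$ is bounded from $\cV$ to $\cH$ and $\cn{B_w}\le C\|w\|_{H^s}$.
\end{lemma}

\begin{proof}
We may assume that $s<\frac d2$. Let $\psi\in\Ran\Pi_\ell$ with $\|\psi\|=1$. For all geodesic balls $B(x,r)$,
\begin{equation}\label{eq:ball}
 \int_{B(x,r)}|\psi|^2\le Cr .
\end{equation}
For $r\ge C/\ell$ this is Sogge's estimate \cite[(4.1)]{So}. For smaller $r$ it follows from the bound $\|\psi\|_{L^\infty}^2\le C\ell^{d-1}$.

The kernel of $(1-\Delta)^{-s}$ is bounded by $C\dist(x,y)^{2s-d}$. Since $d-2s<1$, a dyadic decomposition and \eqref{eq:ball} show that
\[
 \sup_{x}\int_{\Sp^d}\dist(x,y)^{2s-d}\,|\psi(y)|^2\,\rd y\le C .
\]
By Schur's test, $\|\psi(1-\Delta)^{-s}\overline\psi\|\le C$. Hence $\|\psi(1-\Delta)^{-s/2}\|\le C$, that is,
\begin{equation}\label{eq:mult}
 \|f\psi\|\le C\|f\|_{H^s},\quad f\in H^s(\Sp^d).
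\end{equation}

In the coordinates of $\R^{d+1}$ we have $w\cdot\nabla=\sum_{j<k}(x_jw_k-x_kw_j)X_{jk}$, where $X_{jk}=x_j\partial_k-x_k\partial_j$. Each $X_{jk}$ maps $\Ran\Pi_\ell$ into itself with norm $\le\ell$. So \eqref{eq:mult} yields $\|B_w\Pi_\ell\|\le C\|w\|_{H^s}$. Since $B_w$ is continuous from $L^2$ to $L^1$, the estimate \eqref{eq:rel} extends from finite sums of spherical harmonics to all of $\cV$.
\end{proof}

\begin{theorem}\label{thm:scalar}
In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)} there is a constant $\Gamma$ such that, for every $\theta_0\in H^1(M)\setminus\{0\}$ and $N_0:=\|\theta_0\|_{H^1}/\|\theta_0\|_{L^2}$, the solution of \eqref{eq:ADq} satisfies
\[
 \|\theta(t)\|_{H^1}\le\Gamma N_0\|\theta(t)\|_{L^2},\qquad
 \|\theta(t)\|_{L^2}\ge\Gamma^{-1}\e^{-\kappa\Gamma^2N_0^2t}\,\|\theta_0\|_{L^2},\qquad t\ge0.
\]
In cases {\rm(b)} and {\rm(c)} one can take $\Gamma=\e^{C\,\Pe}$. In case {\rm(a)}, $\Gamma$ depends only on $M$, $\Pe$, and the modulus of continuity of $u/\kappa$.
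\end{theorem}

\begin{proof}
Rescaling time, we may assume that $\kappa=1$; this does not change $\Pe$. We extend $u$ and $q$ by zero to $t<0$. Then \eqref{eq:ADq} has the form \eqref{eq:ev} with
\[
 A(t)=B_{u(t)}\Lambda+Q(t),\qquad Q(t):=q(t)-\Delta-\Lambda^2 .
\]

If $w$ is a smooth real vector field, then $B_w$ is a pseudodifferential operator of order $0$ with purely imaginary principal symbol, and so $B_w+B_w^*$ has order $-1$. By Egorov's theorem (see e.g.\ \cite[Chapter~VIII]{Ta}), the operators $B_w^\varphi$, $\varphi\in[0,2\pi]$, form a bounded family of pseudodifferential operators of order $0$. Their symbols are scalar, and hence the commutators $[B_w^\varphi,B_{w'}]$ form a bounded family of order $-1$. The resulting norm bounds involve only finitely many derivatives of $w$ and $w'$. Thus there is $k\in\N$, depending only on $M$, such that for every bounded family $w(t)$ of real $C^k$ vector fields
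\begin{equation}\label{eq:smooth}
 B_{w(t)}\text{ is $\gamma$-regular with }\gamma=C\big(1+\sup_t\|w(t)\|_{C^k}\big)^2 .
\end{equation}

Let $u_\delta(t)$, $0<\delta\le1$, be obtained from $u(t)$ by mollification in $x$ at scale $\delta$, using charts and a partition of unity. We set
\[
 S(t):=B_{u_\delta(t)},\qquad R(t):=B_{u(t)-u_\delta(t)}.
\]
By \eqref{eq:Binf} and Lemma~\ref{lem:cluster}, we have $\cn{S(t)}\le\beta$ and $\|Q(t)\|\le\beta$ with $\beta=C\,\Pe$, independently of $\delta$. Since $\|u_\delta(t)\|_{C^k}\le C\delta^{-k-d}\,\Pe$, the family $S$ is $\gamma$-regular with $\gamma=C\,\Pe^2\delta^{-2(k+d)}$ by \eqref{eq:smooth}.

It remains to estimate $R$. In case (a), $\sup_t\cn{R(t)}\to0$ as $\delta\to0$ by \eqref{eq:Binf} and equicontinuity. In cases (b) and (c),
\[
 \cn{R(t)}\le C\,\Pe\,\delta^\alpha;
\]
here, in case (c), we fix $\alpha\in(0,1)$ with $s-\alpha>\frac{d-1}2$ and apply Lemma~\ref{lem:cluster} with $s-\alpha$ in place of $s$. Hence $A$ is admissible.

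Let $K=\e^{c\beta}$ be the constant in Theorem~\ref{thm:lower}, and choose $\delta$ such that $\cn{R(t)}\le1/K$ for all $t$. In cases (b) and (c) we can take $\delta=(CK\,\Pe)^{-1/\alpha}$, and then $\gamma\le\e^{C\,\Pe}$. Since $N_0\ge1$, the number $N$ in Theorem~\ref{thm:lower} is at most $C\gamma^2N_0$. So the claims hold with $\Gamma=CK\gamma^2$.
\end{proof}

For incompressible flows, the next corollary shows that the mixing scale $\|\theta\|_{H^{-1}}/\|\theta\|_{L^2}$ saturates. It applies, in particular, to solutions with mean value zero.

\begin{corollary}\label{cor:mix}
If, in Theorem~{\rm\ref{thm:scalar}}, $\operatorname{div}u=0$ and $q=0$, then, for all $t\ge0$,
\[
 \|\theta(t)\|_{L^2}\ge\e^{-\kappa\Gamma^2N_0^2t}\,\|\theta_0\|_{L^2},\qquad
 \frac{\|\theta(t)\|_{H^{-1}}}{\|\theta(t)\|_{L^2}}\ge\frac1{\Gamma N_0}.
\]
\end{corollary}

\begin{proof}
Combine the first estimate in Theorem~\ref{thm:scalar} with the energy identity $\frac{\rd}{\rd t}\|\theta\|_{L^2}^2=-2\kappa\|\nabla\theta\|_{L^2}^2$ and with the inequality $\|\theta\|_{L^2}^2\le\|\theta\|_{H^{-1}}\|\theta\|_{H^1}$, respectively.
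\end{proof}

\begin{remark}
i) On $\Sp^2$, case (c) with $s=1$ covers all incompressible flows whose enstrophy $\|\operatorname{curl}u(t)\|_{L^2}^2$ is bounded in time.

ii) Some assumption on the geometry is necessary. By \cite[Theorems~1.2,~1.3]{Rowan}, the conclusion of Theorem~\ref{thm:scalar} fails for uniformly Lipschitz flows on $\T^3$ and for uniformly smooth flows on $\T^4$.

iii) We do not know whether Theorem~\ref{thm:scalar} holds for large velocity fields that are merely bounded, nor whether the exponential dependence of $\Gamma$ on $\Pe$ is necessary.
\end{remark}

\subsection{Floquet solutions}

The proof of Theorem~\ref{thm:scalar} also shows that $A$ is admissible if periodic coefficients $u$, $q$ are extended periodically to $t<0$. Hence Theorem~\ref{thm:floquet} yields the following result.

\begin{theorem}\label{thm:floquetM}
Let $u$ and $q$ be $T$-periodic in $t$, and let one of {\rm(a)}, {\rm(b)}, {\rm(c)} hold.
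\begin{enumerate}
\item[{\rm i)}] The initial values of the Floquet solutions of \eqref{eq:ADq} span a dense subspace of $H^1(M)$. More precisely, every solution is the sum of its Floquet series, grouped according to the spectral clusters of $\Delta$, and this series converges in $H^1(M)$ uniformly for $t\ge0$.
\item[{\rm ii)}] If $M=\Sp^d$, then all but finitely many decay rates fall into groups of the form
\[
 \kappa\,n(n+d-1)+o(n),\qquad n\to\infty .
\]
The number of decay rates in the $n$-th group equals the dimension of the space of spherical harmonics of degree $n$.
\end{enumerate}
\end{theorem}

\end{document}
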